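\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fk}{\mathfrak k}
\newcommand{\cH}{\mathcal H}
\newcommand{\vep}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Spectral Gap for Nielsen Moves]{On the Spectral Gap for Nielsen Moves on Compact Connected Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

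\begin{abstract}
We show that $\Aut(F_3)$ acts with a spectral gap on $K^3$ for every compact connected group $K$, although $\Aut(F_3)$ does not have property (T). Moreover, the gap is bounded below by an explicit constant which does not depend on $K$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Spectral Gap Problem}\

Let $K$ be a compact connected group, and let $F_n$ be the free group of rank $n$. The group $\Aut(F_n)$ acts on
$$
K^n=\Hom(F_n,K),
$$
preserving the Haar probability measure $\mu$. Among the resulting transformations are the {\it Nielsen moves}
$$
T_{ij}:(x_1,\dots,x_i,\dots,x_n)\mapsto(x_1,\dots,x_jx_i,\dots,x_n),\qquad i\ne j.
$$
The action has a {\it spectral gap} if there is no sequence of asymptotically invariant unit vectors of mean zero in $L^2(K^n)$.

Suppose that $K$ is not abelian. For $n=2$ the action is not even ergodic, since it preserves the conjugacy class of the commutator $[x_1,x_2]$ up to inversion. For $n\ge4$ it is ergodic and $\Aut(F_n)$ has Kazhdan's property (T), so there is a gap, uniform in $K$. This leaves the rank $n=3$, where the action is ergodic but property (T) fails.

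\begin{prob}\label{prob}
Does $\Aut(F_3)$ act on $K^3$ with a spectral gap? If so, is the gap uniform in $K$?
\end{prob}

We answer both questions in the affirmative. Write $\Var(f)=\|f-\int f\,d\mu\|^2$.

\begin{thm}\label{thm:Main}
There is an absolute constant $c>0$ such that, for every compact connected group $K$, every $n\ge3$, and every $f\in L^2(K^n)$,
\begin{equation}\label{eq:Main}
\sum_{i\ne j}\|f\circ T_{ij}-f\|^2\ \ge\ c\,n\,\Var(f).
\end{equation}
One may take $c=2^{-40000}$.
\end{thm}

We have made no attempt to optimize $c$. The theorem can be rephrased in terms of the {\it product replacement walk} on $K^n$, whose version for finite groups goes back to \cite{CLMNO}. At each step, this walk rests with probability $1/2$ and otherwise applies a uniformly chosen move $T_{ij}^{\pm1}$.

\begin{cor}\label{cor:walk}
For $n\ge3$, the Markov operator of the product replacement walk has norm at most $1-c/(4n)$ on the functions of mean zero in $L^2(K^n)$.
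\end{cor}

Functions of a single coordinate show that the order $1/n$ is best possible. The gap also persists in subgroups of finite index, some of which map onto non-abelian free groups when $n=3$.

\begin{cor}\label{cor:index}
Let $n\ge3$, and let $\Gamma<\Aut(F_n)$ have finite index. There is a finite set $S\subset\Gamma$ such that, for every compact connected $K$ and every $f\in L^2(K^n)$,
$$
\max_{\gamma\in S}\|f\circ\gamma-f\|^2\ge\frac cn\Var(f).
$$
\end{cor}

Our last consequence concerns random generators. Give $K$ a bi-invariant metric. For $x\in K^3$, let $\ell_\vep(x)$ be the least $\ell\ge1$ such that the words of length at most $\ell$ in $x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}$ are $\vep$-dense in $K$. Up to a bounded factor, most triples do equally well.

\begin{cor}\label{cor:diam}
There is an absolute constant $\theta<1$ with the following property. Let $K$ be a compact connected Lie group, let $\vep>0$, and let $L$ be a median of $\ell_\vep$. Then for all integers $k\ge1$,
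$$
\mu\big\{x\in K^3:\ \ell_\vep(x)\notin[2^{-k}L,\,2^kL]\big\}\le4\,\theta^{2k}.
$$
\end{cor}

Let us recall what was known; see \cite{Lub} for a survey of these actions. Ergodicity for $n\ge3$ was proved by Goldman \cite{Gol} when all simple factors of $K$ are locally $\SU(2)$, and then by Gelander \cite{Gel} for all compact connected Lie groups. Fisher \cite{Fis} used Goldman's theorem to obtain a zero-one law for the conjecture, studied by Gamburd, Jakobson and Sarnak \cite{GJS}, that random elements of $\SU(2)$ have a spectral gap on $L^2(\SU(2))$.

Lubotzky and Pak \cite{LP} observed that property (T) for $\Aut(F_n)$ gives uniform gaps for product replacement walks. That property was later established, with the help of a computer, by Kaluba, Nowak and Ozawa \cite{KNO} for $n=5$, by Kaluba, Kielak and Nowak \cite{KKN} for $n\ge6$, and by Nitsche \cite{Nit} for $n=4$. It fails for $n=3$ by work of McCool \cite{McC}, and Grunewald and Lubotzky \cite{GL} showed that a subgroup of finite index in $\Aut(F_3)$ maps onto a non-abelian free group.

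When $K$ is a torus, the action of $\Aut(F_3)$ factors through $\GL_3(\Z)$, and the gap is classical; see Burger \cite{Bur} for explicit constants. We are not aware of a published answer to Problem \ref{prob} for any non-abelian $K$, including $\SU(2)$. Thus the new case of Theorem \ref{thm:Main} is $n=3$. The larger ranks follow from it, with no appeal to property (T) or to computation.

\subsection{Methods}\

We work inside the three free subgroups of $\Aut(F_3)$ which move only one coordinate. Consider the one generated by $T_{31}$ and $T_{32}$. It fixes $(x_1,x_2)$ and translates $x_3$ by words in $x_1,x_2$. A gap on almost every fiber would amount to the conjecture on random elements mentioned above, and we prove nothing of that kind. We show instead that an almost invariant function must oscillate much faster in $(x_1,x_2)$ than in $x_3$. The same then holds for each of the three coordinates, which is absurd, since one of them carries the highest frequency.

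The mechanism is a dimension count. Let $\pi$ be a unitary representation of $K$, and suppose that $g(y_1,y_2)$ is a vector, depending differentiably on $(y_1,y_2)\in K^2$, which is fixed by both $\pi(y_1)$ and $\pi(y_2)$. Let $W$ be the span of the vectors $\pi(X)g$, with $X$ in the Lie algebra. Differentiating the two equations for $g$ shows that
$$
W\to W\oplus W,\qquad w\mapsto\big(w-\pi(y_1)w,\ w-\pi(y_2)w\big)
$$
is onto. Hence $W=0$. Our main step is a stable version of this argument, in which dimensions are replaced by weighted traces. This is why the dimension of $K$ never enters.

Several parts of the proof have precedents. Comparing the frequencies in different coordinates is the basis of Burger's treatment of the torus \cite{Bur}; see also Shalom \cite{Sha}, who assembles a gap from estimates for subgroups. DeWitt and Dolgopyat \cite{DD} obtain spectral gaps for random diffeomorphisms of a fixed manifold from the growth of frequencies. The idea of differentiating a relation and then comparing kernels by means of a trace appears in free probability, see Mai, Speicher and Weber \cite{MSW}. Smoothing by the resolvent of a Laplacian, with commutators controlled by the Leibniz rule, is used in a similar spirit by Peterson \cite{Pet}. The proof of Theorem \ref{thm:Main} quotes no result from these papers, and needs only the Peter--Weyl theorem.

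\subsection{Plan for the Paper}\

In \S\ref{sec:prelim} we recall the Laplacians on $K^3$ and describe the subgroup moving the last coordinate. In \S\ref{sec:outline} we reduce Theorem \ref{thm:Main} to an estimate for that subgroup on a single eigenspace. The stable dimension count is carried out in \S\ref{sec:lems}, and the estimate is deduced from it in \S\ref{sec:smooth}. The corollaries are proved in \S\ref{sec:cors}.

\subsection{Notation}\

Hilbert spaces are complex. We reserve $\|\cdot\|$ for $L^2$ norms with respect to Haar probability measure, and write $|\cdot|$ for the norm of a vector in any other Hilbert space. For a linear map $A$ defined on a finite-dimensional Hilbert space, $|A|$, $|A|_{\op}$ and $|A|_1$ denote its Hilbert--Schmidt, operator and trace norms, and $\langle A,A'\rangle=\tr(A'^*A)$. We abbreviate $V\oplus V$ to $V^2$.

\section{Preliminaries: Laplacians and Free Subgroups}\label{sec:prelim}

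Throughout this section, $K$ is a compact connected Lie group and $\cH$ is a Hilbert space.

\subsection{The Laplacians}\

Fix an $\Ad$-invariant inner product on the Lie algebra $\fk$ of $K$, and an orthonormal basis $\{X_\alpha\}$. For $X\in\fk$ and a smooth function $f$ on $K^n$, put
$$
\partial_{i,X}f(x)=\frac d{dt}\Big|_{t=0}f(x_1,\dots,\exp(tX)x_i,\dots,x_n),
\qquad
\Delta_i=-\sum_\alpha\partial_{i,X_\alpha}^2 .
$$
For $n=1$ this is the bi-invariant Laplacian of $K$. By the Peter--Weyl theorem, $L^2(K)$ is the orthogonal sum of its eigenspaces. These are finite-dimensional, invariant under translations, and spanned by matrix coefficients of finite-dimensional representations. The eigenvalues are nonnegative. Since $K$ is connected, the eigenvalue $0$ belongs only to the constants.

We call $f:K^n\to\cH$ a {\it polynomial} if it is a finite sum of terms $\phi_1(x_1)\cdots\phi_n(x_n)h$, where the $\phi_i$ are such matrix coefficients and $h\in\cH$. Polynomials are dense in $L^2(K^n,\cH)$. They are preserved by the Nielsen moves, by the operators $\partial_{i,X}$, and by all functions of the commuting operators $\Delta_1,\dots,\Delta_n$. We apply unbounded operators only to polynomials.

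\subsection{The Subgroup Moving One Coordinate}\label{sec:sub}\

Fix arbitrary unitary operators $u_{ij}$ on $\cH$, for $i\ne j$, and define unitary operators on $L^2(K^n,\cH)$ by
\begin{equation}\label{eq:Uij}
(U_{ij}f)(x)=u_{ij}\,f(T_{ij}^{-1}x).
\end{equation}
The twists $u_{ij}$ cost nothing in the proof, and are needed only for Corollary \ref{cor:index}.

Now take $n=3$. Let $\pi$ be the left regular representation of $K$ on $L^2(K,\cH)$. Regard $f\in L^2(K^3,\cH)$ as a function of $y=(y_1,y_2)=(x_1,x_2)$ with values in $L^2(K,\cH)$. Then for $s=1,2$,
\begin{equation}\label{eq:Us}
(U_{3s}f)(y)=U_s(y)f(y),\qquad\text{where}\quad U_s(y):=u_{3s}\,\pi(y_s).
\end{equation}
Here $u_{3s}$ acts on values, and so commutes with $\pi$.

Let $V_\kappa\subset L^2(K,\cH)$ be the eigenspace of the Laplacian with eigenvalue $\kappa$. It is invariant under $\pi$ and $u_{3s}$. On $V_\kappa$, the derived operators $\pi(X)$, $X\in\fk$, are bounded and skew-adjoint, and
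\begin{equation}\label{eq:Cas}
-\sum_\alpha\pi(X_\alpha)^2=\kappa,
\qquad\text{so that}\qquad
\sum_\alpha|\pi(X_\alpha)w|^2=\kappa|w|^2\quad(w\in V_\kappa).
\end{equation}
From \eqref{eq:Us} we read off that
\begin{equation}\label{eq:equiv}
U_s(y)\,\pi(X)=\pi(\Ad(y_s)X)\,U_s(y),
\end{equation}
and that
\begin{equation}\label{eq:dU}
\partial_{s,X}U_s=\pi(X)U_s,\qquad \partial_{t,X}U_s=0\quad(t\ne s).
\end{equation}

\section{Setup and Outline of the Proof}\label{sec:outline}

\subsection{Reduction to Three Variables}\

We prove the following statement, which for $\cH=\C$ and $u_{ij}=1$ is Theorem \ref{thm:Main}. The definition \eqref{eq:Uij} makes sense for any compact group.

\begin{thm}\label{thm:twist}
Let $K$ be a compact connected group, $n\ge3$, and $c=2^{-40000}$. For every $\cH$, every choice of the $u_{ij}$, and every $f\in L^2(K^n,\cH)$,
$$
\sum_{i\ne j}\|f-U_{ij}f\|^2\ge c\,n\,\Var(f).
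$$
\end{thm}

It is enough to treat the following case.

\begin{thm}\label{thm:three}
Let $K$ be a compact connected Lie group, $n=3$, and $c_0=2^{-36007}$. For every $\cH$, every choice of the $u_{ij}$, and every polynomial $f:K^3\to\cH$,
\begin{equation}\label{eq:three}
\sum_{i\ne j}\|f-U_{ij}f\|^2\ge c_0\Var(f).
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:twist} assuming Theorem \ref{thm:three}]
Let $K$ be any compact connected group. A polynomial on $K^3$ involves finitely many representations of $K$, so it factors through the cube of a connected Lie quotient of $K$. The quotient map respects Haar measure and the Nielsen moves. Hence \eqref{eq:three} holds for polynomials on $K^3$, and by density for all $f\in L^2(K^3,\cH)$.

Now let $n\ge3$. Let $E_i$ be the operator of integration in $x_i$, and for a set $I$ of three indices put $E_I=\prod_{i\in I}E_i$. Apply \eqref{eq:three} in the variables indexed by $I$, with $L^2(K^{n-3},\cH)$ in place of $\cH$. This gives
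$$
c_0\|f-E_If\|^2\le\sum_{i,j\in I,\ i\ne j}\|f-U_{ij}f\|^2 .
$$
We sum over $I$. On the right, each pair $(i,j)$ occurs $n-2$ times. On the left, the $E_i$ are commuting orthogonal projections. On each of their joint eigenspaces other than the constants, some $E_i$ vanishes, and hence $E_I$ vanishes for at least $\binom{n-1}2$ sets $I$. Therefore
$$
c_0\binom{n-1}2\Var(f)\le(n-2)\sum_{i\ne j}\|f-U_{ij}f\|^2 .
$$
The claim follows, since $c_0(n-1)/2\ge c_0n/3\ge cn$.
\end{proof}

\subsection{Decomposition by the Highest Frequency}\

From now until the end of \S\ref{sec:smooth}, $K$ is a Lie group and $n=3$. For $\{i,j,k\}=\{1,2,3\}$, let $Q_i$ be the orthogonal projection onto the sum of those joint eigenspaces of $(\Delta_1,\Delta_2,\Delta_3)$ whose eigenvalues satisfy
\begin{equation}\label{eq:Qi}
\kappa_i>0,\qquad \kappa_j+\kappa_k\le2\kappa_i .
\end{equation}
The two moves which change $x_i$ control $Q_if$, up to an error which we can make as small as we like.

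\begin{thm}\label{thm:Qi}
For each $i$, each integer $M\ge1$, and each polynomial $f:K^3\to\cH$,
\begin{equation}\label{eq:Qibnd}
\|Q_if\|^2\le54\cdot4^M\sum_{j\ne i}\|f-U_{ij}f\|^2+\frac{2916}M\Var(f).
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:three} assuming Theorem \ref{thm:Qi}]
Every triple $(\kappa_1,\kappa_2,\kappa_3)\ne(0,0,0)$ satisfies \eqref{eq:Qi} when $\kappa_i$ is its largest entry. The triple $(0,0,0)$ belongs only to the constants. Hence
$$
\Var(f)\le\sum_{i=1}^3\|Q_if\|^2\le54\cdot4^M\sum_{i\ne j}\|f-U_{ij}f\|^2+\frac{8748}M\Var(f).
$$
Take $M=18000$. The last term is then at most $\frac12\Var(f)$, and $108\cdot4^M\le2^{36007}$.
\end{proof}

\subsection{Reduction to a Single Eigenspace}\label{sec:single}\

We return to the setting of \S\ref{sec:sub}, and consider $V=V_\kappa$ with $\kappa=1$. For a polynomial $g:K^2\to V$, define $Dg:K^2\to V^2$ by
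$$
(Dg)(y)=\big(g(y)-U_1(y)g(y),\ g(y)-U_2(y)g(y)\big).
$$
Let $N=\Delta_1+\Delta_2$, acting on polynomials on $K^2$ with values in $V$ or $V^2$. Let $Q$ be the spectral projection of $N$ for the interval $[0,2]$.

\begin{prop}\label{prop:single}
For each integer $M\ge1$ and each polynomial $f:K^2\to V$,
$$
\|Qf\|^2\le54\cdot4^M\|Df\|^2+\frac{2916}M\|f\|^2 .
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:Qi} assuming Proposition \ref{prop:single}]
By symmetry we may take $i=3$. Write $f=\sum_\kappa f_\kappa$, where $f_\kappa$ is a polynomial on $K^2$ with values in $V_\kappa$. This decomposition is orthogonal, and it is respected by $Q_3$, $U_{31}$ and $U_{32}$. Also $Q_3f_0=0$.

Fix $\kappa>0$. Multiplying the inner product on $\fk$ by $\kappa$ divides all three Laplacians by $\kappa$, and changes neither $Q_3$ nor the $U_{3s}$. After this rescaling, Proposition \ref{prop:single} applies to $f_\kappa$, and $Qf_\kappa=Q_3f_\kappa$. Thus
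$$
\|Q_3f_\kappa\|^2\le54\cdot4^M\sum_{s=1}^2\|f_\kappa-U_{3s}f_\kappa\|^2+\frac{2916}M\|f_\kappa\|^2 .
$$
Summing over $\kappa>0$, and using $\sum_{\kappa>0}\|f_\kappa\|^2\le\Var(f)$, gives \eqref{eq:Qibnd}.
\end{proof}

It remains to prove Proposition \ref{prop:single}. We first bound $\|g\|$ in terms of $Dg$ and derivatives, see \eqref{eq:diff}. We then remove the derivatives by applying this bound to smoothings of $f$ at $M$ different scales.

\section{Some Lemmata}\label{sec:lems}

\subsection{A Stable Dimension Count}\label{sec:count}\

This subsection is pure linear algebra. Let $\mathcal E$ be a finite-dimensional Hilbert space, $V$ a Hilbert space, and $\pi$ a linear map from $\mathcal E$ to the bounded operators on $V$. For $w\in V$, define
$$
G_w:\mathcal E\to V,\qquad G_w(X)=\pi(X)w .
$$
Let $U_1,U_2$ be unitary on $V$, and $A_1,A_2$ unitary on $\mathcal E$. We assume that
\begin{equation}\label{eq:hyp}
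|G_w|=|w|,\qquad U_s\pi(X)=\pi(A_sX)U_s
\end{equation}
for all $w\in V$, $X\in\mathcal E$, and $s=1,2$. Define
\begin{align*}
D&:V\to V^2,& Dw&=\big((1-U_1)w,\ (1-U_2)w\big),\\
B&:\mathcal E\to\mathcal E^2,& BX&=\big((1-A_1)X,\ (1-A_2)X\big).
\end{align*}

Fix $v\in V$, and set
$$
\delta_s=|v-U_sv|,\qquad\delta=|Dv|=(\delta_1^2+\delta_2^2)^{1/2},
$$
$$
G=G_v,\qquad\widehat G=G\oplus G:\mathcal E^2\to V^2 .
$$
By \eqref{eq:hyp} we have $U_sG=G_{U_sv}A_s$, and hence
\begin{equation}\label{eq:almost}
|U_sG-GA_s|=|G_{U_sv-v}|=\delta_s .
\end{equation}

For $\vep>0$, we use the following smooth substitute for the projection of $\mathcal E^2$ onto $\ker B^*$:
$$
\Pi=\vep^2(\vep^2+BB^*)^{-1}=1-B\rho B^*,\qquad\text{where}\quad\rho=(\vep^2+B^*B)^{-1}.
$$
Then $0\le\Pi\le1$ and $B^*\Pi=\vep^2\rho B^*$. Since $t/(\vep^2+t^2)\le1/(2\vep)$ for $t\ge0$, the singular value decomposition of $B$ gives
\begin{equation}\label{eq:res}
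|\rho B^*|_{\op}\le\frac1{2\vep},\qquad|B^*\Pi|_{\op}\le\frac\vep2 .
\end{equation}

The first lemma is a weighted form of the inequality $\dim\ker B^*\ge\dim\mathcal E$. It is the step which requires two unitaries, and therefore three coordinates.

\begin{lem}\label{lem:lower}
We have
$$
\langle\widehat G,\widehat G\Pi\rangle\ge|v|^2-\frac{\sqrt2\,\delta|v|}\vep .
$$
\end{lem}

\begin{proof}
Put $C=G^*G$ and $\widehat C=C\oplus C$, so that $C\ge0$ and $\tr C=|v|^2$. By cyclicity of the trace,
\begin{align*}
\langle\widehat G,\widehat G\Pi\rangle=\tr(\Pi\widehat C)
&=2\tr C-\tr(\rho B^*\widehat CB)\\
&=2\tr C-\tr(\rho B^*BC)-\tr\big(\rho B^*(\widehat CB-BC)\big).
\end{align*}
As $0\le\rho B^*B\le1$, we have $\tr(\rho B^*BC)\le\tr C$. So by \eqref{eq:res},
\begin{equation}\label{eq:low1}
\langle\widehat G,\widehat G\Pi\rangle\ge|v|^2-\frac1{2\vep}|\widehat CB-BC|_1 .
\end{equation}
The two components of $\widehat CB-BC$ are $A_sC-CA_s=A_s(C-A_s^*CA_s)$, and
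$$
C-A_s^*CA_s=(U_sG)^*(U_sG)-(GA_s)^*(GA_s).
$$
Now $|Y^*Y-Y'^*Y'|_1\le(|Y|+|Y'|)\,|Y-Y'|$ for any $Y,Y':\mathcal E\to V$. By \eqref{eq:almost}, the $s$-th component therefore has trace norm at most $2|v|\delta_s$. Hence
$$
|\widehat CB-BC|_1\le2|v|(\delta_1+\delta_2)\le2\sqrt2\,\delta|v|.
$$
Inserting this into \eqref{eq:low1} proves the lemma.
\end{proof}

In the next lemma, $H$ will eventually be the derivative of a function $g$, and $Z$ the derivative of $Dg$.

\begin{lem}\label{lem:point}
Let $J=G_{U_1v}\oplus G_{U_2v}:\mathcal E^2\to V^2$. Let $H:\mathcal E^2\to V$ be any linear map, and put $Z=DH-J$. Then
\begin{equation}\label{eq:point}
|v|^2\le10\,\delta\,|H|+16\,|Z|^2+16\,\delta^2 .
\end{equation}
\end{lem}

\begin{proof}
We may assume $v\ne0$. We bound $\langle\widehat G,\widehat G\Pi\rangle$ from above. Since $\widehat G=DH-Z-(J-\widehat G)$,
\begin{equation}\label{eq:up1}
\langle\widehat G,\widehat G\Pi\rangle=\langle H,D^*\widehat G\Pi\rangle-\langle Z+(J-\widehat G),\widehat G\Pi\rangle .
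\end{equation}
By \eqref{eq:hyp}, we have $|J-\widehat G|=\delta$ and $|\widehat G\Pi|\le\sqrt2|v|$. The restriction of $D^*\widehat G-GB^*$ to the $s$-th copy of $\mathcal E$ is
$$
GA_s^{-1}-U_s^{-1}G=U_s^{-1}(U_sG-GA_s)A_s^{-1}.
$$
So $|D^*\widehat G-GB^*|=\delta$ by \eqref{eq:almost}, and then \eqref{eq:res} gives
$$
|D^*\widehat G\Pi|\le|GB^*\Pi|+\delta\le\frac\vep2|v|+\delta .
$$
Putting these bounds into \eqref{eq:up1} and comparing with Lemma \ref{lem:lower}, we get
$$
|v|^2-\frac{\sqrt2\,\delta|v|}\vep\le|H|\Big(\frac\vep2|v|+\delta\Big)+\sqrt2\,|v|\,(|Z|+\delta).
$$
If $\delta>0$, take $\vep=2\sqrt2\,\delta/|v|$; if $\delta=0$, let $\vep\to0$. In both cases,
$$
\tfrac12|v|^2\le(1+\sqrt2)\,\delta|H|+\sqrt2\,|v|\,(|Z|+\delta).
$$
The last term is at most $\frac14|v|^2+4|Z|^2+4\delta^2$. Since $4(1+\sqrt2)<10$, we obtain \eqref{eq:point}.
\end{proof}

\subsection{Two Differential Inequalities}\

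We go back to the setting of \S\ref{sec:single}, so that $\kappa=1$. Let $\mathcal E=\fk\otimes\C$, and extend $\pi(X)$, $\Ad(y_s)X$ and $\partial_{s,X}$ complex linearly in $X$. For a polynomial $g$ on $K^2$, let $\nabla g(y)$ be the linear map on $\mathcal E^2$ given by
$$
\nabla g(y)(X,Y)=\partial_{1,X}g(y)+\partial_{2,Y}g(y).
$$
Integration by parts shows that
\begin{equation}\label{eq:grad}
\|\nabla g\|^2:=\int_{K^2}|\nabla g(y)|^2\,dy=\langle Ng,g\rangle=\|N^{1/2}g\|^2 .
\end{equation}

\begin{lem}\label{lem:diff}
Every polynomial $g:K^2\to V$ satisfies
\begin{equation}\label{eq:diff}
\|g\|^2\le10\,\|Dg\|\,\|\nabla g\|+16\,\|\nabla(Dg)\|^2+16\,\|Dg\|^2 .
\end{equation}
\end{lem}

\begin{proof}
Fix $y\in K^2$. In \S\ref{sec:count}, take $U_s=U_s(y)$ and $A_s=\Ad(y_s)$. The hypotheses \eqref{eq:hyp} hold by \eqref{eq:Cas} and \eqref{eq:equiv}. Take $v=g(y)$ and $H=\nabla g(y)$, so that $\delta=|(Dg)(y)|$. By \eqref{eq:dU} and the Leibniz rule,
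$$
\nabla(Dg)(y)(X,Y)=D\big(H(X,Y)\big)-\big(\pi(X)U_1v,\ \pi(Y)U_2v\big).
$$
In other words, $\nabla(Dg)(y)=DH-J=Z$. Now integrate \eqref{eq:point} over $y$, using the Cauchy--Schwarz inequality on the first term.
\end{proof}

\begin{lem}\label{lem:comm}
Every polynomial $g:K^2\to V$ satisfies
$$
\|NDg-DNg\|\le3\big(\|g\|+\|\nabla g\|\big).
$$
\end{lem}

\begin{proof}
By \eqref{eq:dU} and \eqref{eq:Cas},
$$
N(U_sg)-U_sNg=U_sg-2\sum_\alpha\pi(X_\alpha)\,U_s\,\partial_{s,X_\alpha}g .
$$
The map $w\mapsto(\pi(X_\alpha)w)_\alpha$ is an isometry by \eqref{eq:Cas}, and the $\pi(X_\alpha)$ are skew-adjoint. Passing to the adjoint map, we find that
$$
\Big|\sum_\alpha\pi(X_\alpha)w_\alpha\Big|^2\le\sum_\alpha|w_\alpha|^2
$$
for any vectors $w_\alpha\in V$. Hence each of the two components of $NDg-DNg$ has norm at most $\|g\|+2\|\nabla g\|$. The lemma follows, as $2\sqrt2<3$.
\end{proof}

\section{Smoothing and Averaging over Scales}\label{sec:smooth}

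We keep the same notation, and fix a polynomial $f:K^2\to V$. For $R\ge2$, set
$$
g_R=(1+N/R^2)^{-1}f,\qquad\beta_R=\frac{\|g_R\|+\|\nabla g_R\|}R .
$$
Roughly speaking, $\beta_R$ measures the part of $f$ on which $N$ is of size $R^2$.

\begin{prop}\label{prop:scale}
For every $R\ge2$,
\begin{equation}\label{eq:scale}
\|Qf\|^2\le54\,R^2\|Df\|^2+486\,\beta_R^2 .
\end{equation}
\end{prop}

\begin{proof}
Write $g=g_R$ and $\eta=R\|Df\|+3\beta_R$. Applying $D$ to the identity $f=g+Ng/R^2$ gives
$$
(1+N/R^2)Dg=h,\qquad\text{where}\quad h=Df+\frac{NDg-DNg}{R^2}.
$$
By Lemma \ref{lem:comm}, we have $\|h\|\le\eta/R$. For $t\ge0$,
$$
\frac1{1+t/R^2}\le1,\qquad\frac{t^{1/2}}{1+t/R^2}\le\frac R2 .
$$
These bounds, together with \eqref{eq:grad} and the definition of $\beta_R$, yield
$$
\|Dg\|\le\frac\eta R,\qquad\|\nabla(Dg)\|\le\frac\eta2,\qquad\|\nabla g\|\le R\beta_R\le\frac{R\eta}3 .
$$
Inserting them into \eqref{eq:diff}, and recalling that $R\ge2$, we get
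$$
\|g\|^2\le\Big(\frac{10}3+4+\frac{16}{R^2}\Big)\eta^2\le12\,\eta^2 .
$$
On the range of $Q$, we have $1+N/R^2\le3/2$. Hence
$$
\|Qf\|^2\le\tfrac94\|g\|^2\le27\,\eta^2\le27\big(2R^2\|Df\|^2+18\,\beta_R^2\big),
$$
which is \eqref{eq:scale}.
\end{proof}

No single $\beta_R$ need be small, but most of them are.

\begin{lem}\label{lem:sum}
We have $\sum_{k\ge1}\beta_{2^k}^2\le6\|f\|^2$.
\end{lem}

\begin{proof}
Let $\psi(t)=t/(1+t)^2$. Since $\|g_R\|\le\|f\|$, it follows from \eqref{eq:grad} that
$$
\beta_R^2\le\frac2{R^2}\|f\|^2+2\big\langle\psi(N/R^2)f,f\big\rangle .
$$
We have $\psi(0)=0$, and $\psi(t)\le\min(t,1/t)$ for $t>0$. Summing two geometric series gives $\sum_{k\ge1}\psi(4^{-k}t)\le8/3$ for all $t\ge0$. Therefore
$$
\sum_{k\ge1}\beta_{2^k}^2\le\Big(\frac23+\frac{16}3\Big)\|f\|^2=6\|f\|^2 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:single}]
By Lemma \ref{lem:sum}, there is some $1\le k\le M$ with $\beta_{2^k}^2\le6\|f\|^2/M$. Apply \eqref{eq:scale} with $R=2^k$, noting that $486\cdot6=2916$.
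\end{proof}

In view of the reductions in \S\ref{sec:outline}, this establishes Theorem \ref{thm:twist}, and with it Theorem \ref{thm:Main}.

\section{Proofs of the Corollaries}\label{sec:cors}

\begin{proof}[Proof of Corollary \ref{cor:walk}]
With $\cH=\C$ and $u_{ij}=1$, the Markov operator is
$$
P=\frac12+\frac1{4n(n-1)}\sum_{i\ne j}(U_{ij}+U_{ij}^{-1})
=1-\frac1{4n(n-1)}\sum_{i\ne j}(1-U_{ij})^*(1-U_{ij}).
$$
The first expression shows that $P\ge0$. The second, combined with \eqref{eq:Main}, shows that $P\le1-c/(4n)$ on functions of mean zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:index}]
Write $\mathcal A=\Aut(F_n)$, and let $t_{ij}\in\mathcal A$ be the Nielsen automorphism which acts as $T_{ij}$. For $a\in\mathcal A$, put $af=f\circ a^{-1}$. Choose representatives $a_1,\dots,a_m$ for $\mathcal A/\Gamma$, and write
$$
t_{ij}a_k=a_{k'}\gamma_{ijk},\qquad\gamma_{ijk}\in\Gamma,
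$$
where $k\mapsto k'$ is a permutation depending on $(i,j)$. Let $S$ be the set of all the $\gamma_{ijk}$; it does not depend on $K$.

Take $\cH=\C^m$ with standard basis $e_k$, and let $u_{ij}e_k=e_{k'}$. The function $F=\sum_k(a_kf)\,e_k$ satisfies
$$
\Var(F)=m\Var(f),\qquad\|F-U_{ij}F\|^2=\sum_k\|f-\gamma_{ijk}f\|^2 .
$$
Theorem \ref{thm:twist} then gives $\sum_{i\ne j}\sum_k\|f-\gamma_{ijk}f\|^2\ge cnm\Var(f)$. The sum has $n(n-1)m$ terms, so one of them is at least $(c/n)\Var(f)$. Finally, $\|f-\gamma f\|=\|f\circ\gamma-f\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:diam}]
This is the usual passage from a spectral gap to concentration, going back to Gromov and Milman \cite{GM}. It is classical that almost every pair of elements of $K$ generates a dense subgroup (see \cite{Gel}), so $L$ is finite. Each entry of $x$ is a word of length at most two in the entries of $T_{ij}^{\pm1}x$, and conversely. So one step of the walk changes $\ell_\vep$ by a factor of at most $2$.

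Let $\theta=1-c/12$, and let $P$ be the Markov operator for $n=3$. Put
$$
\Omega=\{\ell_\vep\le L\},\qquad\Omega'=\{\ell_\vep>2^kL\}.
$$
No sequence of $k$ steps joins these sets, so $\langle P^k\mathbf 1_\Omega,\mathbf 1_{\Omega'}\rangle=0$. By Corollary \ref{cor:walk},
$$
\mu(\Omega)\mu(\Omega')=\big|\big\langle P^k(\mathbf 1_\Omega-\mu(\Omega)),\mathbf 1_{\Omega'}\big\rangle\big|
\le\theta^k\big(\mu(\Omega)\mu(\Omega')\big)^{1/2}.
$$
As $\mu(\Omega)\ge1/2$, we conclude that $\mu(\Omega')\le2\theta^{2k}$. The same argument applies to the sets $\{\ell_\vep\ge L\}$ and $\{\ell_\vep<2^{-k}L\}$, and adding the two bounds finishes the proof.
\end{proof}

\end{document}
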